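\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb,geometry,booktabs,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\Q}{\mathbb Q}
\newcommand{\K}{\mathbb K}
\newcommand{\E}{\mathbb E}
\newcommand{\m}{\mathbf m}
\newcommand{\cL}{\mathcal L}
\newcommand{\cF}{\mathcal F}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\dimh}{\dim_{\mathrm H}}

\begin{document}

\title[Projections of diagonal self-affine measures]{Projections of diagonal self-affine measures in every dimension, with or without resonance}
\author{Claude}
\date{Autonomous unpublished manuscript}

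\begin{abstract}
Let $\mu$ be a self-affine measure on $\R^d$ generated by maps with diagonal linear parts. We prove that
$$\dimh\pi\mu=\min\{k,\dimh\mu\}$$
for every linear $\pi:\R^d\to\R^k$ which is injective on each member of an explicit countable family of $k$-planes. No separation or irrationality is assumed. When no two coordinates resonate, the family consists of the coordinate planes. When the maps share their linear part, the result holds for all ergodic measures.
\end{abstract}
\maketitle

\section{Introduction}

Write $\dimh\mu=\inf\{\dimh E:\mu(E)>0\}$. By the theorems of Marstrand and Mattila, a probability measure $\mu$ on $\R^d$ satisfies
\begin{equation}\label{expected}
\dimh\pi\mu=\min\{k,\dimh\mu\}
\end{equation}
for almost every linear map $\pi:\R^d\to\R^k$, $1\le k\le d$. For a measure defined by dynamics one expects much more: \eqref{expected} should fail only for an algebraic reason which is visible in the definition of $\mu$.

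Hochman and Shmerkin \cite{HS} confirmed this for separated self-similar measures with dense rotations, and for products of a $\times2$-invariant and a $\times3$-invariant measure. Self-affine measures with irreducible linear parts are treated in \cite{BHR,BKK,LPZ}, and ergodic measures on self-similar sets in \cite{JR}. For planar self-similar measures without rotations, exceptional directions do occur. Wu \cite{Wu} showed that they are countable in number, and the recent proofs of the exact overlaps conjecture by OpenAI \cite{OA} and by Kittle and Kogler \cite{KK} identify them.

This paper concerns diagonal systems $\Phi=\{\varphi_i(x)=A_ix+a_i\}_{i\in\Gamma}$ on $\R^d$. Here $\Gamma$ is finite and
$$A_i=\operatorname{diag}(\lambda_1(i),\dots,\lambda_d(i)),\qquad 0<|\lambda_j(i)|<1.$$
Let $\Pi:\Gamma^\N\to\R^d$ be the coding map. The self-affine measures of $\Phi$ are the images under $\Pi$ of Bernoulli measures with positive weights. We say that two coordinates $j,j'$ \emph{resonate} if
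\begin{itemize}
\item $|\lambda_j(i)|=|\lambda_{j'}(i)|$ for all $i\in\Gamma$, or
\item all the numbers $\log|\lambda_j(i)|$, $\log|\lambda_{j'}(i)|$, $i\in\Gamma$, are rational multiples of one another.
\end{itemize}
This is an equivalence relation, and we call its classes \emph{resonance classes}. After earlier work on carpets and separated systems \cite{FJS,FFS,BKPW}, Py\"or\"al\"a \cite[Theorem 1.1]{Py} proved \eqref{expected} for self-affine measures and non-principal $\pi$ when $d=2$, $k=1$ and the two coordinates do not resonate. See \cite{Fa} for a survey, which includes subsequent work of D.-J. Feng on planar sets.

We remove the restrictions on $d$, on $k$ and on resonance. Let $\K\subset\R$ be the countable field generated by the entries of all $A_i$ and $a_i$. Let $\cL$ be the countable family of subspaces of $\R^d$ spanned by vectors of $\K^d$, each of which is supported in a single resonance class. We include $\{0\}$ in $\cL$.

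\begin{theorem}\label{main}
Let $\Phi$ be a diagonal system on $\R^d$ and let $\mu=\Pi\nu$, where either
\begin{enumerate}
\item[(I)] $\nu$ is a Bernoulli measure with positive weights, or
\item[(II)] all $A_i$ are equal and $\nu$ is any ergodic shift-invariant measure.
\end{enumerate}
Then every linear map $\pi:\R^d\to\R^k$ satisfies
\begin{equation}\label{bound}
\dimh\pi\mu\ \ge\ \min_{L\in\cL}\big\{\dim\pi L+(\dimh\mu-\dim L)^+\big\}.
\end{equation}
In particular, \eqref{expected} holds if $\pi$ is injective on every $k$-dimensional $L\in\cL$.
\end{theorem}

\begin{corollary}\label{cor-affine}
Let $\mu$ be as in Theorem \ref{main}.
\begin{enumerate}
\item If no two coordinates resonate, then \eqref{expected} holds for every $\pi$ whose $k\times k$ minors are all non-zero.
\item If $d=2$, then \eqref{expected} holds for $\pi(x,y)=x+ty$ whenever $t\notin\K$, whether or not the coordinates resonate.
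\end{enumerate}
\end{corollary}

The theorem of \cite{Py} is the planar Bernoulli case of (1). Note that (1) asks only for pairwise irrationality. Case (II) applies to toral endomorphisms.

\begin{corollary}\label{cor-torus}
Let $T=\operatorname{diag}(m_1,\dots,m_d)$, with integers $m_j\ge2$, act on the torus $[0,1)^d$.
\begin{enumerate}
\item Suppose that the $m_j$ are pairwise multiplicatively independent and that no $k\times k$ minor of $\pi$ vanishes. Then \eqref{expected} holds for every $T$-ergodic $\mu$, and $\dimh\pi E=\min\{k,\dimh E\}$ for every closed $T$-invariant set $E$.
\item For arbitrary $m_j$, the map $\pi(x)=\sum_jt_jx_j$ satisfies \eqref{expected} for all $T$-ergodic $\mu$ if and only if $(t_j)_{j\in R}$ is linearly independent over $\Q$ for each resonance class $R$.
\end{enumerate}
\end{corollary}

Measures carried by a coordinate $k$-plane show that the condition on minors is needed. The proof of Corollary \ref{cor-torus} gives a self-affine measure on the $2\times4$ grid whose set of exceptional $t$ is exactly $\K=\Q$, so Corollary \ref{cor-affine}(2) is sharp as well. For unequal $A_i$ the theorem fails for general ergodic $\nu$, since $\nu$ may be carried by a subsystem with more resonances. We do not determine which of the remaining maps $\pi$ are exceptional for a given $\mu$, nor the value of $\dimh\pi\mu$ for them.

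The proof also computes $\dimh\mu$ in the absence of exact overlaps. Rapaport \cite[Theorem 1.2]{Ra} proved the following formula for equal $A_i$ and left open the removal of this assumption; Z. Feng \cite{ZF} had treated unequal $A_i$ under exponential separation.

\begin{theorem}\label{lyapunov}
Let $\mu$ be the self-affine measure with weights $(p_i)$, let $H=-\sum_ip_i\log p_i$, and order the coordinates so that $\chi_j=-\sum_ip_i\log|\lambda_j(i)|$ is non-decreasing. Suppose that the functions $|\lambda_1|,\dots,|\lambda_d|$ on $\Gamma$ are distinct, and that in each coordinate distinct words give distinct maps of $\R$. Then
$$\dimh\mu=\sum_{j=1}^d\min\Big\{1,\frac{(H-\chi_1-\dots-\chi_{j-1})^+}{\chi_j}\Big\}.$$
\end{theorem}

\subsection{On the proof}
We first replace $\mu$ by the law of a sum of independent random vectors. In case (I) this is done by conditioning on linear parts, as in \cite{SSS,ZF}. In case (II) we use Austin's weak Pinsker theorem \cite{Au}. We then average entropy over scales, in the spirit of \cite{HS}. As in \cite{FFS,BKPW,Py}, the magnifications are products of slice measures, and the problem becomes one about projections of such products.

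At this point \cite{Py} uses Marstrand's theorem. That is not available here, because the relative scalings of the factors may range over a curve or even a finite set. Instead, we adjoin to the projection the coordinates along which the slices are taken. The result is again a sum of independent vectors, contracted non-conformally. Our main tool, Proposition \ref{structure}, says that after a quotient by saturated directions, the partial sums of such a series carry no entropy below their natural scale. We apply it twice. At exponential scales it separates the resonance classes from each other. At infinitesimal scales it shows that within a class, only $\K$-linear relations can lose entropy.

Saturated subspaces come from Hochman \cite{Ho}. Three ideas in Section \ref{sec-structure} come from the solution of the exact overlaps conjecture \cite{OA,KK} and its diagonal extension \cite{Ra}: decomposing a measure into two-point measures, exploiting the small entropy of its convolution powers, and adding up the contributions of intervals of rapidly increasing lengths. Adapted partitions were used for this purpose in \cite{Ra}. We need these tools in a random environment, so we prove them in full.

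\begin{table}[ht]
\caption{Notation}
\begin{tabular}{@{}ll@{}}
\toprule
$H(Z;B)$, $H_t(Z)$ & Entropy at the scale of a matrix $B$, and at scale $e^{-t}$\\
$h(Z)$, $\bar Z$ & Entropy rate and quotient of a random series\\
$X$, $\mu_\omega$, $\Delta$ & Random vector of a model, its law, and the number \eqref{Delta}\\
$C$, $R$ & A block of coordinates, and a resonance class\\
$u_C$, $w_R$ & Phases of the suspension flow\\
$Y$, $S$ & Magnified vector, and the coordinates defining the slices\\
$\Psi(s)$ & $\min_{L\in\cL}\{\dim\pi L+(s-\dim L)^+\}$\\
\bottomrule
\end{tabular}
\end{table}

\section{Preliminaries}

\subsection{Entropy}
Logarithms are natural, $H$ is Shannon entropy and $I$ is mutual information. The letter $G$ denotes a standard Gaussian vector independent of everything else. For a random vector $Z$ in $\R^q$, an invertible matrix $B$ and a random variable $S$, put
$$H(Z;B\mid S)=H(\lfloor B^{-1}Z\rfloor\mid S),\qquad H_t(Z\mid S)=H(Z;e^{-t}\Id\mid S).$$
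We omit $S$ when it is trivial. This quantity changes by $O(1)$ if $Z$ is translated by a function of $S$, or perturbed by $BU$ with $U$ bounded or $U=G$. Since $I(Z;Z+BG\mid\lfloor B^{-1}Z\rfloor)$ and $H(\lfloor B^{-1}Z\rfloor\mid Z+BG)$ are $O_q(1)$, we have
\begin{equation}\label{gauss}
H(Z;B\mid S)=I(Z;Z+BG\mid S)+O_q(1).
\end{equation}
Among laws supported in a fixed ball, $I(Z;Z+BG)$ depends weakly continuously on the law of $Z$. We also use the standard inequalities
\begin{equation}\label{dimfacts}
\dimh\operatorname{law}(Z)\le\liminf_{t\to\infty}H_t(Z)/t,\qquad
\dimh(E+F)\le\dimh E+\dim_{\mathrm P}F;
\end{equation}
for the first, in which $Z$ is bounded, see \cite{FLR}.

\subsection{Random series}
Let $(\Theta,P,\sigma)$ be an invertible ergodic system. To each $\theta\in\Theta$ attach measurably an invertible $q\times q$ matrix $D(\theta)$ and a probability measure $p_\theta$ on $\R^q$. Assume that for some $\rho<1$ and $M\ge2$ we have $\|D\|\le\rho$ and $\|D^{-1}\|\le M$, and that $p_\theta$ is carried by at most $M$ points of $B(0,M)$. Define $D_n=D_n(\theta)$ for $n\in\Z$ by $D_0=\Id$ and $D_{n+1}=D_nD(\sigma^n\theta)$. For fixed $\theta$, take independent \emph{digits} $\xi_n$ with laws $p_{\sigma^n\theta}$, and put
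$$Z_{[m,n)}=\sum_{m\le i<n}D_i\xi_i,\qquad Z=Z_{[0,\infty)}.$$
We call $Z$ a \emph{random series}. Entropies are always computed with $\theta$ fixed, so they are functions of $\theta$. The \emph{rate} of $Z$, a version of the projection entropy of \cite{FH}, is
$$h(Z)=\int I(\xi_0;Z)\,dP.$$

\begin{lemma}\label{rate}
We have $H(Z;D_n)/n\to h(Z)$ almost everywhere and boundedly, and
$$\int\big(H(Z;D_{n+K})-H(Z;D_n)\big)\,dP\le Kh(Z)+O(1)\qquad(n,K\ge0).$$
If $D=D'\oplus D''$ and correspondingly $Z=(Z',Z'')$, then $H(Z'';D''_n\mid Z')/n\to h(Z)-h(Z')$ almost everywhere.
\end{lemma}

\begin{proof}
Put $\iota_n=I(\xi_0;Z''+D''_nG\mid Z')$ and $\iota=I(\xi_0;Z)-I(\xi_0;Z')$. Data processing gives $\iota_n\le\iota$, and lower semicontinuity of mutual information then gives $\iota_n\to\iota$. By \eqref{gauss} and the chain rule,
$$H(Z'';D''_n\mid Z')=\sum_{m=0}^{n-1}\iota_{n-m}(\sigma^m\theta)+O(1).$$
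Maker's ergodic theorem gives the last assertion. The others follow by taking $Z'$ trivial.
\end{proof}

A measurable family $V=(V_\theta)$ of subspaces is \emph{equivariant} if $D(\theta)V_{\sigma\theta}=V_\theta$. Put $\chi(V)=-\int\log|\det(D(\theta)|_{V_{\sigma\theta}})|\,dP$. The orthogonal projection $\bar Z$ of $Z$ to $V_\theta^\perp$ is, in measurable orthonormal frames, again a random series. We call it the \emph{quotient} and denote its matrices by $\bar D$.

\begin{lemma}\label{quotient}
Let $U$ be a random vector of norm $O(1)$, with projection $\bar U$ to $V_\theta^\perp$. For $n\ge0$,
$$H(U;D_n)\le H(\bar U;\bar D_n)-\log|\det(D_n|_{V_{\sigma^n\theta}})|+O(1).$$
Equality holds up to $O(1)$ if $U$ has an independent summand which is uniform on the unit ball of $V_\theta$. In particular, $h(Z)\le\chi(V)+h(\bar Z)$.
\end{lemma}

\begin{proof}
By \eqref{gauss}, $H(U;D_n)+\log|\det D_n|$ is the differential entropy of $U+D_nG$, up to $O(1)$. So the two sides differ by the differential entropy of the $V_\theta$-component of $U+D_nG$ given its $V_\theta^\perp$-component. This is bounded above because the variance is bounded. It is bounded below when the uniform summand is present.
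\end{proof}

\subsection{Models}
A \emph{model} consists of a finite set $\Lambda$, invertible diagonal contractions $A_x$ with entries in $\K$ and finitely supported laws $p_x$ on $\K^d$ for $x\in\Lambda$, and an ergodic measure $\m$ on $\Lambda^\Z$. We require that the resonance classes of $(A_x)$ are those of $\Phi$, and that either (I) $\m$ is Bernoulli with positive weights, or (II) all $A_x$ are equal. Let $\mu_\omega$ be the law of the random series
$$X=X(\omega)=\sum_{n\ge0}A_{\omega_0}\cdots A_{\omega_{n-1}}\xi_n,\qquad \xi_n\sim p_{\omega_n}.$$
For a set $J$ of coordinates, $X_J$ is the corresponding part of $X$, and $h(J)=h(X_J)$.

A \emph{block} is a maximal set $C$ of coordinates on which the diagonal entries of each $A_x$ have a common modulus, denoted $e^{-r_C(x)}$. Put
$$s^C_n(\omega)=\sum_{0\le i<n}r_C(\omega_i),\qquad\chi_C=\int r_C(\omega_0)\,d\m,$$
and let $r_-,r_+$ be the least and greatest of all $r_C(x)$. An ordering $C_1,\dots,C_p$ of the blocks is \emph{admissible} if $\chi_{C_1}\le\dots\le\chi_{C_p}$. Given one, let $J_C$ be the union of the blocks preceding $C$, and set
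\begin{equation}\label{Delta}
\Delta=\sum_C\frac{h(J_C\cup C)-h(J_C)}{\chi_C}
=\sum_{j=1}^ph(C_1\cup\dots\cup C_j)\Big(\frac1{\chi_{C_j}}-\frac1{\chi_{C_{j+1}}}\Big),
\end{equation}
where $1/\chi_{C_{p+1}}=0$. The second form shows that $\Delta$ is the same for all admissible orderings.

\begin{lemma}\label{modeldim}
We have $\limsup_{t\to\infty}t^{-1}\int H_t(X)\,d\m\le\Delta$. For every $\omega$ we have $\dimh\pi\mu_\omega\ge\liminf_{t\to\infty}H_t(\pi X)/t$.
\end{lemma}

\begin{proof}
Put $n_j=\lfloor t/\chi_{C_j}\rfloor$, and let $X_j(n)$ be the part of $\lfloor(A_{\omega_0}\cdots A_{\omega_{n-1}})^{-1}X\rfloor$ in $C_1\cup\dots\cup C_j$. For almost every $\omega$, the variables $X_j(n_j)$ determine $X$ to within $e^{-t+o(t)}$. Reveal them in the order $j=p,\dots,1$. By Lemma \ref{rate},
$$H_t(X)\le\sum_jH\big(X_j(n_j)\mid X_j(n_{j+1})\big)+o(t)=t\Delta+o(t).$$
As $H_t(X)=O(t)$, this can be integrated.

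Now suppose $\dimh\pi\mu_\omega<\alpha$. For infinitely many integers $t$, some union of at most $e^{\alpha t}$ cubes of side $e^{-t}$ has $\pi\mu_\omega$-mass at least $t^{-2}$. Let $n=\lceil t/r_-\rceil$. The words $(\xi_0,\dots,\xi_{n-1})$ for which $\pi X_{[0,n)}$ is within $O(e^{-t})$ of these cubes have probability at least $t^{-2}$. By McDiarmid's inequality, a random word differs from one of them in at most $n^{2/3}$ places, with probability $1-o(1)$. Such changes translate $\pi X_{[0,n)}$ by one of $e^{o(t)}$ vectors. Hence $H_t(\pi X)\le\alpha t+o(t)$ for these $t$.
\end{proof}

\subsection{Suspension flows}
For a block $C$, let $\Theta_C$ be the set of triples $(\omega,u,z)$, where $\omega\in\Lambda^\Z$, $0\le u\le r_C(\omega_0)$, and $z$ is a diagonal matrix with entries $\pm1$. We identify $(\omega,r_C(\omega_0),z)$ with $(\sigma\omega,0,z\operatorname{sgn}A_{\omega_0})$. The flow $\cT_t$ on the compact space $\Theta=\prod_C\Theta_C$ adds $t$ to every $u$. For $\theta=(\omega^C,u_C,z^C)_C$, written with $u_C<r_C(\omega^C_0)$, put
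$$n_C(t)=\max\{n:s^C_n(\omega^C)\le u_C+t\}.$$
We will follow the orbit of $\theta_\omega=(\omega,0,\Id)_C$.

\begin{lemma}\label{apart}
For $\m$-almost every $\omega$, all blocks $C\ne C'$ and all $K$, the set $\{n:|s^C_n-s^{C'}_n|\le K\}$ has density zero. Consequently, at $\theta_\omega$, so has $\{t:|n_C(t)-n_{C'}(t)|\le K\}$.
\end{lemma}

\begin{proof}
The first assertion is clear if $\chi_C\ne\chi_{C'}$. Otherwise we are in case (I), and $s_n^C-s_n^{C'}$ is a centred random walk of positive variance. Cut time into stretches of length $b$. The number of visits to $[-K,K]$ in a stretch is at most the square root of the number of pairs of times in it at which the positions differ by at most $2K$. These bounds are i.i.d., and have mean $o(b)$ by the central limit theorem. Apply the law of large numbers and let $b\to\infty$. Finally, $|n_C(t)-n_{C'}(t)|\le K$ implies $|s^C_n-s_n^{C'}|\le(K+1)r_+$ for $n=n_C(t)$.
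\end{proof}

Call a resonance class $R$ \emph{arithmetic} if the numbers $r_C(x)$, for $C\subset R$ and $x\in\Lambda$, generate a discrete group $a_R\Z$, $a_R>0$. Then $e^{a_R}\in\K$. For distinct arithmetic classes, $a_R/a_{R'}\notin\Q$. On the orbit closure of $\theta_\omega$, the phases $u_C$ with $C\subset R$ have a common residue $w_R\in[0,a_R)$ modulo $a_R$. A non-arithmetic class is a single block $C$, and then we put $w_R=u_C$.

\begin{lemma}\label{limits}
For $\m$-almost every $\omega$, almost every ergodic component $P$ of every weak limit point of $T^{-1}\int_0^T\delta_{\cT_t\theta_\omega}\,dt$, as $T\to\infty$, has the following properties.
\begin{enumerate}
\item[(P1)] Each $(\omega^C,u_C)$ is distributed according to the normalized restriction of $\m\times\mathrm{Leb}$.
\item[(P2)] For all vectors $c_R$ in a Euclidean space, not all zero, and all $\varepsilon>0$,
$$P\Big(\Big|\sum_Re^{w_R}c_R\Big|\le\varepsilon\max_R|c_R|\Big)=O(\varepsilon^{1/d}).$$
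\item[(P3)] In case (I), the symbols $\omega^C_n$, for all $C$ and $n\ge1$, are i.i.d. and independent of $(u_C,(\omega^C_n)_{n\le0})_C$.
\end{enumerate}
\end{lemma}

\begin{proof}
Property (P1) follows from Birkhoff's theorem and the ergodicity of the suspension of $\m$.

In case (I) we identify the limit, ignoring the signs $z^C$. If the values of $r_C$ generate a discrete group, the \emph{residue} of $C$ is $u_C$ modulo this group; otherwise it is trivial. Along our orbit the residues follow a linear flow on a torus. Let $P^0$ be the measure under which they have Haar measure on their orbit closure and, given them, the pairs $(\omega^C,u_C)$ are independent, each with the law in (P1) conditioned on its residue.

Let $f_C$ be a function of $\omega^C_{-b},\dots,\omega^C_b$ and $u_C$, continuous in $u_C\in[0,r_+]$. Let $\bar f_C$ be its conditional mean given the residue, and put $g_C(t)=(f_C-\bar f_C)(\cT_t\theta_\omega)$. Note that $\bar f_C(\cT_t\theta_\omega)$ does not depend on $\omega$. Fix a set $\cS$ of blocks and $C\in\cS$, and let $\cF_t$ be generated by the $\omega_n$ with $n\le n_C(t)$. The renewal theorem gives
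$$|\E(g_C(t)\mid\cF_{t-K})|\le\varepsilon_K\quad(t\ge K),\qquad\varepsilon_K\to0\text{ as }K\to\infty.$$
Let $g(t)$ be the product of $\prod_{C'\in\cS}g_{C'}(t)$, of $\prod_{C'\notin\cS}\bar f_{C'}(\cT_t\theta_\omega)$, and of the indicator of the event
$$n_C(t-K)\ge n_{C'}(t)+b\quad\text{for all }C'\in\cS\setminus\{C\}.$$
The product of all factors other than $g_C(t)$ is $\cF_{t-K}$-measurable, so $\E(g(t)\mid\cF_{t-K})=O(\varepsilon_K)$. Also, $g(t)$ is $\cF_{t+(b+1)r_+}$-measurable. So the bounded variables $g(t)-\E(g(t)\mid\cF_{t-K})$ are orthogonal at distances above $K+(b+1)r_+$, and their time averages tend to $0$ almost surely. By Lemma \ref{apart}, the indicators for $C\in\cS$ sum to $1$ off a set of $t$ of density zero. Summing over $C$ and non-empty $\cS$ and letting $K\to\infty$, we see that $\prod f_C$ and $\prod\bar f_C$ have the same time average. Thus the limit is $P^0$.

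The measure $P^0$ satisfies (P3). It is also ergodic. Indeed, by (P3) and the renewal theorem, the correlation at a large time $t$ between two such products is changed by $o(1)$ if the later one is replaced by $\prod\bar f_C$, and the linear flow is ergodic. So almost every component $P$ projects to $P^0$.

It remains to prove (P2). Put $a_R=r_+$ for non-arithmetic $R$. Such classes occur only in case (I), where their phases have bounded densities and are independent of each other and of the residues. The arithmetic $w_R$ have Haar measure on their orbit closure, by unique ergodicity. So the law of $(w_R)$ is at most a constant times Haar measure on a subtorus of $\prod_R\R/a_R\Z$ which projects onto every pair of coordinates. The Lie algebra of this subtorus contains a vector $(b_R)$ with distinct entries. By Fubini's theorem it suffices to prove (P2) along each segment $(w_R+sb_R)$, $0\le s\le1$.

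Projecting onto the longest $c_R$, we may assume that the $c_R$ are scalars with $\max|c_R|=1$. On each of $O(1)$ pieces of the segment, the sum equals $f(s)=\sum c'_Re^{b_Rs}$, with $|c_R'|$ comparable to $|c_R|$. The Vandermonde determinant shows that $\max_{0\le i<d}|f^{(i)}(s)|$ is bounded below. After a further subdivision into $O(1)$ intervals, a single $|f^{(i)}|$ is bounded below on each of them. The usual sublevel set estimate gives $\mathrm{Leb}\{|f|\le\varepsilon\}=O(\varepsilon^{1/d})$.
\end{proof}

\section{Local entropy averages}

Fix a model. For $\theta\in\Theta$, let $X^C$ be \emph{independent} random vectors with laws $\mu_{\omega^C}$, one for each block. Given an admissible ordering, define
$$Y=\big(e^{u_C}(z^CX^C)_C\big)_C\in\R^d,\qquad S=\big((z^CX^C)_{J_C}\big)_C.$$
Given $S$, the law of $Y$ is a product of slice measures. For $\ell\in\N$, let $F_\ell(\theta)$ be the minimum of $H_\ell(\pi Y\mid S)$ over the admissible orderings.

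\begin{proposition}[Product structure]\label{product}
For $\m$-almost every $\omega$ and every $\ell$, as $T\to\infty$,
$$\frac{H_T(\pi X)}T\ge\frac1T\int_0^T\frac{F_\ell(\cT_t\theta_\omega)}{\ell}\,dt-O(1/\ell)-o(1).$$
\end{proposition}

\begin{proof}
Let $W$ be the word formed by the first $\lceil\ell/r_-\rceil$ digits of $X(\omega)$. The conditional law $\operatorname{law}(W\mid X_J)$ is a function of the digit sequence. Put
$$\gamma_m(\omega)=\sum_J\E\big\|\operatorname{law}(W\mid X_J)-\E\big(\operatorname{law}(W\mid X_J)\mid\xi_0,\dots,\xi_{m-1}\big)\big\|_1.$$
By martingale convergence, $\gamma_m\to0$ boundedly.

Fix $m$. By Lemma \ref{apart}, for all $t$ outside a set of density zero there is an admissible ordering for which the numbers $n_j=n_{C_j}(t)$ satisfy $n_{j-1}\ge n_j+m$. Fix such a $t$ and write $J_j=J_{C_j}$.

We construct a Markov chain of digit sequences $\xi^{(p)},\dots,\xi^{(1)}$, each with the law of $\xi$. Start with $\xi^{(p)}=\xi$. Obtain $\xi^{(j-1)}$ by resampling $\xi^{(j)}$ conditionally on its first $n_j$ digits and on the value of $X_{J_j}$. Then $\xi^{(j)}$ gives the same value of $X_{C_j}$ as $\xi$ does, and its first $n_j$ digits are those of $\xi^{(1)}$.

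Let $\cF$ be generated by the first $n_1$ digits of $\xi^{(1)}$, and let $W_j$ be the word of $\lceil\ell/r_-\rceil$ digits of $\xi^{(j)}$ starting at $n_j$. Then $e^tX$ is the sum of an $\cF$-measurable vector, an error $O(e^{-\ell})$, and a bounded vector $y(W_1,\dots,W_p)$. Here $y$ is the truncation of the series defining $Y$ at $\cT_t\theta_\omega$. Since conditioning decreases entropy,
\begin{equation}\label{increment}
H_{t+\ell}(\pi X)-H_t(\pi X)\ge H_\ell\big(\pi y(W_1,\dots,W_p)\mid\cF\big)-O(1).
\end{equation}

The word $W_1$ is independent of $\cF$; call its law $\eta'_1$. For $j\ge2$, the law $\eta_j$ of $W_j$ given $\xi^{(j-1)},\dots,\xi^{(1)}$ is the function $\operatorname{law}(W\mid X_{J_j})$ for $\sigma^{n_j}\omega$, evaluated at $(\xi^{(j-1)}_n)_{n\ge n_j}$. Let $\eta_j'$ be its conditional expectation given the first $m$ of these digits. They are the digits of $\xi^{(1)}$ in $[n_j,n_j+m)$, and these intervals are disjoint. So the $\eta_j'$ are $\cF$-measurable and independent. Revealing $W_1,\dots,W_p$ in turn gives
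$$\E\big\|\operatorname{law}(W_1,\dots,W_p\mid\cF)-\eta_1'\times\dots\times\eta_p'\big\|_1\le\sum_j\gamma_m(\sigma^{n_j}\omega).$$
By independence, $\eta'_1\times\dots\times\eta'_p$ is distributed as a conditional expectation of the law, given $S$, of the initial words of $X^{C_1},\dots,X^{C_p}$. By concavity of entropy, the right side of \eqref{increment} is therefore at least
$$F_\ell(\cT_t\theta_\omega)-O(1)-\vartheta\Big(\sum_j\gamma_m(\sigma^{n_j}\omega)\Big).$$
Here $\vartheta$ is a concave modulus of continuity for entropy on a finite set whose size depends only on $\ell$ and the model.

Average over $0\le t\le T$. The left side of \eqref{increment} averages to at most $(\ell H_T(\pi X)+O(\ell^2))/T$. Each $n$ equals $n_C(t)$ on an interval of length at most $r_+$. So by Birkhoff's theorem the argument of $\vartheta$ has upper average $O(\int\gamma_m\,d\m)$. Let $m\to\infty$.
\end{proof}

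\section{Proof of Theorem \ref{main}}

The function $\Psi(s)=\min_{L\in\cL}\{\dim\pi L+(s-\dim L)^+\}$ is non-decreasing and $1$-Lipschitz. The following projection theorem for products of slices is proved in Section \ref{sec-key}.

\begin{proposition}\label{key}
Let $P$ be as in Lemma \ref{limits}. For every admissible ordering and $P$-almost every $\theta$,
$$\lim_{\ell\to\infty}H_\ell(\pi Y\mid S)/\ell\ge\Psi(\Delta).$$
\end{proposition}

\begin{proposition}\label{modeltheorem}
In every model, $\dimh\pi\mu_\omega\ge\Psi(\Delta)$ for $\m$-almost every $\omega$.
\end{proposition}

\begin{proof}
Choose $T_n\to\infty$ along which $H_T(\pi X)/T$ tends to its lower limit and the orbit averages of $\theta_\omega$ converge to some $P'$.

By \eqref{gauss}, $F_\ell$ is within $O(1)$ of a continuous function of the $u_C$, the $z^C$ and the distributions of the random measures $\operatorname{law}(X^C_C\mid X^C_J)$. Each of these distributions is a Borel function of $\omega^C$ alone, with values in a compact metric space. Approximate it in $\m$-mean by a locally constant function. The resulting error is small on average along the orbit, by Birkhoff's theorem, and under $P'$, by (P1). After this approximation the function is continuous off the $P'$-null set where some $u_C$ vanishes. So Lemma \ref{modeldim} and Proposition \ref{product} give
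$$\dimh\pi\mu_\omega\ge\int F_\ell/\ell\,dP'-O(1/\ell).$$
Let $\ell\to\infty$ and apply Proposition \ref{key} to the ergodic components of $P'$.
\end{proof}

\subsection{The case (I)}\label{caseI}
Fix $N$. Draw a word $\mathtt i\in\Gamma^N$ according to $\nu$, and let $A_{\mathtt i}$ be the linear part of the composition $\varphi_{\mathtt i}$. Let $\Lambda$ be the set of values of $A_{\mathtt i}$, let $\m$ be the Bernoulli measure given by its law, and let $p_x$ be the law of $\varphi_{\mathtt i}(0)$ given $A_{\mathtt i}=x$. This is a model, and $\mu=\int\mu_\omega\,d\m$. Hence $\dimh\pi\mu\ge\Psi(\Delta)$.

The matrices commute, so $\#\Lambda\le(N+1)^{\#\Gamma}$. Only the first $O(t/N)$ symbols of $\omega$ matter at scale $e^{-t}$. So \eqref{dimfacts} and Lemma \ref{modeldim} give
\begin{equation}\label{Deltalower}
\dimh\mu\le\Delta+O(N^{-1}\log N).
\end{equation}
Letting $N\to\infty$ proves \eqref{bound}.

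\subsection{The case (II)}
Let $\mathtt i=(i_n)_{n\in\Z}$ be the stationary process with law $\nu$, and let $\varepsilon>0$. Austin's theorem \cite{Au} states that an ergodic automorphism is isomorphic to the product of a Bernoulli shift and a system of entropy less than $\varepsilon$. Taking finite generators, we write $\mathtt i$ as a stationary function of two independent finite-valued processes $\zeta$ and $\beta$, where $\zeta$ is ergodic of entropy less than $\varepsilon$ and $\beta$ is i.i.d. (If $\nu$ has entropy zero, take $\zeta=\mathtt i$.)

Choose a sliding block code $\mathtt i'$, in which $i'_n$ depends on $(\zeta,\beta)$ in $[n-K,n+K]$, such that $i_0\ne i_0'$ has probability less than $\varepsilon$. Take $N>2K/\varepsilon$. Reset $i'_n$ to a fixed symbol unless $[n-K,n+K]$ lies in one of the intervals $[lN,(l+1)N)$. Almost surely, $\mathtt i$ and $\mathtt i'$ differ on a set of upper density at most $2\varepsilon$. If $A$ is the common linear part, then
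$$\Pi\mathtt i-\Pi\mathtt i'=\sum_{n\ge0}A^n(a_{i_n}-a_{i'_n}).$$
Counting the positions and values of the non-zero terms shows that this lies in a fixed $\sigma$-compact set $F$ with $\dim_{\mathrm P}F\le c(\varepsilon)$, where $c(\varepsilon)\to0$ as $\varepsilon\to0$.

Let $\omega_l$ be the word of $\zeta$ on $[lN,(l+1)N)$. Given $\zeta$, the words of $\mathtt i'$ on these intervals are independent, and the law of the $l$th depends only on $\omega_l$. The law of $\omega$ has finitely many ergodic components $\m$, each of entropy less than $\varepsilon N$. So the law of $\Pi\mathtt i'$ is a finite mixture of measures $\mu'=\int\mu_\omega\,d\m$ coming from models with matrix $A^N$.

As in \eqref{Deltalower}, $\dimh\mu'\le\Delta+O(\varepsilon)$ for each of these models. If $\mu'(E)>0$, then $\mu(E+F)>0$. Thus \eqref{dimfacts} gives $\Delta\ge\dimh\mu-c(\varepsilon)-O(\varepsilon)$ for each of them. Conversely, if $\pi\mu(E)>0$, then $\pi\mu'(E-\pi F)>0$ for one of them. By Proposition \ref{modeltheorem},
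$$\dimh\pi\mu\ge\Psi(\dimh\mu)-2c(\varepsilon)-O(\varepsilon),$$
and \eqref{bound} follows.

\subsection{Conclusion and corollaries}
Suppose that $\pi$ is injective on the $k$-dimensional members of $\cL$. Every $L\in\cL$ contains such a member or is contained in one, so $\dim\pi L=\min\{k,\dim L\}$. Hence $\Psi(s)\ge\min\{k,s\}$. The upper bound in \eqref{expected} is trivial, so Theorem \ref{main} is proved.

If no two coordinates resonate, then $\cL$ consists of the coordinate subspaces. In the plane, every line in $\cL$ is spanned by a vector of $\K^2$. This gives Corollary \ref{cor-affine}.

\begin{proof}[Proof of Corollary \ref{cor-torus}]
Digit expansions put every $T$-ergodic measure in case (II), with $\K=\Q$. By Kenyon and Peres \cite{KP}, a non-empty closed invariant set $E$ carries an ergodic measure of dimension $\dimh E$. This proves (1) and the sufficiency in (2).

For necessity, fix a class $R$. For $j\in R$, let $\mu_j$ have i.i.d. digits in base $m_j$, with positive weights chosen so that $\sum_{j\in R}\dimh\mu_j<1$. Put $\mu_j=\delta_0$ for $j\notin R$, and $\mu=\prod_j\mu_j$. This measure is $T$-ergodic. Suppose that $\sum_{j\in R}c_jt_j=0$ for a non-zero integer vector $c$, and let $b>\max|c_j|$ be a common power of the $m_j$, $j\in R$. Then $\mu$ is self-similar with ratio $1/b$ and digit set $\{0,\dots,b-1\}^R$, and $\dimh\mu$ is the entropy of a digit divided by $\log b$. The positive and negative parts of $c$ are distinct digits with the same image under $\pi$. So the projected digit has smaller entropy, and $\dimh\pi\mu<\dimh\mu<1$.
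\end{proof}

\section{Proof of Proposition \ref{key}}\label{sec-key}

A random series is of \emph{finite type} if $D$ is positive and diagonal and one of the following holds:
\begin{enumerate}
\item[(F1)] $D$ is constant and all digits lie in one finite set;
\item[(F2)] $D(\theta)$ and $p_\theta$ are functions of a state $y(\theta)$, and $y_n=y(\sigma^n\theta)$ is an irreducible finite Markov chain.
\end{enumerate}
The next proposition is proved in Section \ref{sec-structure}.

\begin{proposition}\label{structure}
Every random series $Z$ has an equivariant family $V$ such that $h(Z)=\chi(V)+h(\bar Z)$ and, for every $K\in\N$,
\begin{equation}\label{shallow}
\int H(\bar Z_{[0,N)};\bar D_{KN})\,dP\le Nh(\bar Z)+o(N).
\end{equation}
If $Z$ is of finite type, $V$ can be chosen so that moreover
\begin{equation}\label{deep}
\int H(\bar Z_{[0,N)})\,dP\le Nh(\bar Z)+o(N).
\end{equation}
\end{proposition}

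We also need to know what $V$ can look like. When $D$ is positive and diagonal, call two coordinates $i,j$ \emph{linked} if the functions $\log((D_n)_{ii}/(D_n)_{jj})$, $n\ge0$, form a tight family under $P$. This is an equivalence relation.

\begin{lemma}\label{split}
An equivariant family is the direct sum of its intersections with the coordinate subspaces of the linked classes. If $D$ is scalar on a class, the corresponding summand is constant.
\end{lemma}

\begin{proof}
A subspace is spanned by its non-zero vectors of minimal support, and a minimal support determines its vector $v$ up to a scalar. The collection of minimal supports of $V_\theta$ is invariant, hence constant. For $i,j$ in one of them, the function $g=\log|v_i/v_j|$ satisfies $g-g\circ\sigma^n=\log((D_n)_{ii}/(D_n)_{jj})$. So $i$ and $j$ are linked. The last assertion follows from ergodicity.
\end{proof}

Fix $P$ as in Lemma \ref{limits} and an admissible ordering. Let $\tau>r_+$ and let $Q$ be a linear map on $\R^d$. Grouping the digits of each $X^C$ according to the intervals $[n_C(l\tau),n_C((l+1)\tau))$ writes $(S,QY)$ as a random series over $\cT_\tau$, or over any of its ergodic components. Its matrix $D$ is positive and diagonal. It equals $e^{-\tau}$ on the coordinates of $QY$, and $\exp(-s^{C'}_{n_C(\tau)}(\omega^C))$ on the coordinates of $S$ that come from the block $C'$ of $X^C$.

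By Lemma \ref{apart} and (P1), no coordinate of $S$ is linked to one of $QY$. So by Lemma \ref{split}, every equivariant family has the form
\begin{equation}\label{form}
V_\theta=V'_\theta\oplus W,\qquad\chi(V)=\chi(V')+\tau\dim W,
\end{equation}
where $V'$ is equivariant for $S$ and $W$ is a fixed subspace of the target of $Q$.

The map $\cT_\tau$ is ergodic for all but countably many $\tau$. Hence by Lemma \ref{rate} the limit
\begin{equation}\label{delta}
\delta(Q)=\lim_{\ell\to\infty}\frac{H_\ell(QY\mid S)}\ell=\frac{h(S,QY)-h(S)}\tau
\end{equation}
exists and is constant $P$-almost everywhere. Let $Y_R\in\R^d$ be the part of $Y$ in the resonance class $R$, and define $\delta_R(Q)$ in the same way from $QY_R$. Independence of the $X^C$ and Lemma \ref{rate}, applied to each $X_{J_C\cup C}$, give
\begin{equation}\label{total}
\sum_R\delta_R(\Id)=\Delta.
\end{equation}
Finally, $e^{u_C-w_R}$ takes finitely many values for $C\subset R$, all in $\K$. Therefore
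\begin{equation}\label{values}
(Y_R)_{[0,N)}\in e^{w_R}B_{R,N},\qquad B_{R,N}\subset\K^R,\qquad\#B_{R,N}\le e^{O(N)},
\end{equation}
for sets $B_{R,N}$ which do not depend on $\theta$.

\begin{claim}\label{between}
There is a subspace $W\subset\R^k$ such that $Q=\pi\bmod W$ satisfies
$$\delta(\pi)\ge\dim W+\sum_R\delta_R(Q).$$
\end{claim}

\begin{proof}
Take $\tau$ with $\cT_\tau$ ergodic and apply Proposition \ref{structure} to $(S,\pi Y)$. Write $V$ as in \eqref{form}. The quotient is $(\bar S,QY)$, where $\bar S$ is the quotient of $S$ by $V'$. We compare $QY=\sum_RQY_R$ with the tuple $\widehat Y=(QY_R)_R$.

There are $e^{O(N)}$ tuples $(c_R)$ with $c_R\in Q(B_{R,N}-B_{R,N})$. Fix $K$ large. By (P2), outside a set of $\theta$ of measure $e^{O(N)-(K-1)\tau N/d}=o(1)$, all of them satisfy
$$\Big|\sum_Re^{w_R}c_R\Big|\le\sqrt k\,e^{-\tau KN}\quad\Longrightarrow\quad\max_R|c_R|\le e^{-\tau N}.$$
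For such $\theta$, by \eqref{values}, the cell of $QY_{[0,N)}$ at scale $e^{-\tau KN}$ determines $\widehat Y_{[0,N)}$ to within $O(e^{-\tau N})$. So the level $KN$ cell of $(\bar S,QY)_{[0,N)}$ determines the level $N$ cell of $(\bar S,\widehat Y)$ up to $O(1)$ choices. For the other $\theta$, the entropy of the latter cell is $O(N)$. Now \eqref{shallow} gives $h(\bar S,\widehat Y)\le h(\bar S,QY)$. By Lemma \ref{quotient},
$$h(S,\pi Y)\ge\tau\dim W+\chi(V')+h(\bar S,\widehat Y)\ge\tau\dim W+h(S,\widehat Y).$$
Subtract $h(S)$ and use \eqref{delta}, noting that the $Y_R$ are independent given $S$.
\end{proof}

\begin{claim}\label{within}
For every class $R$ and linear map $Q$ there is a subspace $L_R$, spanned by vectors of $\K^R$, such that
$$\delta_R(Q)\ge\dim QL_R+(\delta_R(\Id)-\dim L_R)^+.$$
\end{claim}

\begin{proof}
Only the part $S_R$ of $S$ that comes from the $X^C$ with $C\subset R$ affects $\delta_R$. We first realize $(S_R,QY_R)$ as a series of finite type.

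Suppose that $R$ is arithmetic. Take $\tau>r_+$ to be a common multiple of all $r_C(x)$, $C\subset R$, and pass to a typical ergodic component of $P$ under $\cT_\tau$. There $w_R$ is constant, so the $u_C$ with $C\subset R$ take finitely many values. In case (II) we have $n_C(\tau)=\tau/r_C$, and (F1) holds. In case (I), use the state
$$y=\big(u_C,z^C,\omega^C_0,\dots,\omega^C_{n_C(\tau)}\big)_{C\subset R}.$$
Replacing the signs under $P$ by independent uniform signs gives an invariant measure $P^*$ with $P\ll P^*$. By (P3), under $P^*$ and given $w_R$, the process $(y_n)$ is a stationary finite Markov chain. Its ergodic components are irreducible chains, so (F2) holds.

Suppose that $R$ is a non-arithmetic block $C$. Drop the factor $e^{u_C}$, which does not affect $\delta_R$, and use the original digits of $X^C$. The base map is now $(\omega,z)\mapsto(\sigma\omega,z\operatorname{sgn}A_{\omega_0})$. Take an ergodic component of $\m\times\text{uniform}$ which is charged by $P$. Then (F2) holds with $y=(\omega_0,z)$. We put $\tau=\chi_C$.

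In both situations \eqref{form} and \eqref{delta} hold for $(S_R,QY_R)$, with the same proofs. Take $V=V'\oplus W$ satisfying \eqref{deep}, and let $L_R$ be the span of $\{v\in\K^R:Qv\in W\}$. For fixed $\theta$, the values of a partial sum of $Y_R$ lie in one scalar multiple of $\K^R$. So two values with the same image under $Q\bmod W$ agree modulo $L_R$. Thus \eqref{deep} gives
$$h(\bar S_R,Y_R\bmod L_R)\le h(\bar S_R,QY_R\bmod W).$$
As before, Lemma \ref{quotient} yields $h(S_R,QY_R)\ge\tau\dim W+h(S_R,Y_R\bmod L_R)$, that is,
$$\delta_R(Q)\ge\dim W+\delta_R(\Id\bmod L_R).$$
We have $QL_R\subset W$, and passing to the quotient by $L_R$ lowers $H_\ell$ by at most $\ell\dim L_R+O(1)$. The claim follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
Take $W$ and $Q$ from Claim \ref{between}, take the $L_R$ from Claim \ref{within}, and put $L=\bigoplus_RL_R\in\cL$. By \eqref{total},
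$$\delta(\pi)\ge\dim W+\sum_R\dim QL_R+(\Delta-\dim L)^+\ge\dim\pi L+(\Delta-\dim L)^+.$$
The right side is at least $\Psi(\Delta)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{lyapunov}]
Use the model of Section \ref{caseI}. Its blocks are single coordinates, with exponents $N\chi_j$. Proposition \ref{modeltheorem} with $\pi=\Id$ and \eqref{Deltalower} show that $\Delta\to\dimh\mu$ as $N\to\infty$. Clearly $h(J)\le N\min\{H,\sum_{j\in J}\chi_j\}$.

As in Claim \ref{within}, $(zX)_J$ satisfies (F2) with $y=(\omega_0,z)$. No two of its coordinates are linked, so the family $V$ of Proposition \ref{structure} is a coordinate subspace. If $V=\R^J$, then $h(J)=N\sum_{j\in J}\chi_j$. Otherwise some coordinate survives in the quotient. Given $\omega$, its partial sums determine the underlying word, so \eqref{deep} gives $h(J)\ge NH-\log\#\Lambda$. Hence $h(J)/N\to\min\{H,\sum_{j\in J}\chi_j\}$. Substitute this in \eqref{Delta}.
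\end{proof}

\section{Proof of Proposition \ref{structure}}\label{sec-structure}

\subsection{Saturated directions}
Let $\eta_n$ be the law of $Z_{[-n,\infty)}$. Let $\Sigma_\theta$ be the set of $v\in\R^q$ such that
$$\lim_{n\to\infty}\|f*\eta_n-f*\eta_n*\delta_v\|_1=0\quad\text{for every probability density }f.$$
The norm is non-increasing in $n$ and equicontinuous in $v$, and it suffices to test countably many $f$. So $\Sigma_\theta$ is a closed subgroup which depends measurably on $\theta$.

\begin{lemma}\label{saturation}
$\Sigma$ is an equivariant family of subspaces, and the quotient by it satisfies $h(Z)=\chi(\Sigma)+h(\bar Z)$.
\end{lemma}

\begin{proof}
Since $\eta_n(\theta)=D(\theta)\eta_{n+1}(\sigma\theta)$, we have $\Sigma_\theta=D(\theta)\Sigma_{\sigma\theta}$. Let $g(\theta)\in(0,\infty]$ be the distance from the identity component of $\Sigma_\theta$ to the rest of $\Sigma_\theta$. The set $\{g<\infty\}$ is invariant and $g\le\rho\,g\circ\sigma$. By recurrence, $g=\infty$ almost everywhere, so $\Sigma_\theta$ is a subspace.

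Fix $K$, and let $U$ be independent and uniform on the unit ball of $\Sigma_\theta$. The laws of $Z_{[-n,\infty)}+D_KG$ and $Z_{[-n,\infty)}+D_KG+U$ approach each other in total variation as $n\to\infty$. The conditional entropy of $\lfloor D_K^{-1}\,\cdot\,\rfloor$ given $\lfloor\,\cdot\,\rfloor$ is uniformly continuous in total variation, since a unit cube meets $O_K(1)$ cells. For the second vector, condition further on $Z_{[-n,0)}$ and $G$. This gives
$$\liminf_{n\to\infty}\big(H(Z_{[-n,\infty)};D_K)-H(Z_{[-n,\infty)};\Id)\big)\ge H(Z+U;D_K)-O(1),$$
with a constant independent of $K$. By stationarity and Lemma \ref{rate}, the left side has integral at most $Kh(Z)+O(1)$. By Lemma \ref{quotient}, the right side has integral $K\chi(\Sigma)+Kh(\bar Z)+o(K)$. Let $K\to\infty$. The reverse inequality is in Lemma \ref{quotient}.
\end{proof}

\subsection{Pairings}
Let $\eta$ be a finitely supported probability measure and $B$ an invertible matrix. A \emph{pairing at scale $B$} is a decomposition
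$$\eta=\eta'+\sum_\alpha c_\alpha\frac{\delta_{x_\alpha}+\delta_{x'_\alpha}}2,\qquad\eta'\ge0,\quad c_\alpha\ge0,\quad1\le|B^{-1}(x_\alpha-x_\alpha')|\le M.$$
Let $\kappa(\eta,B)$ be the largest possible value of $\sum c_\alpha$; compare the Bernoulli content of \cite[Definition 3.1]{Ra}. It is concave in $\eta$. We use the same notation for random vectors. The function $\phi(x)=x\log(e/x)$ is increasing and concave on $[0,1]$, and it dominates the binary entropy.

\begin{lemma}\label{upper}
If $U$ is finitely supported and $N\le N'$, then
$$H(U;D_{N'})-H(U;D_N)\le O\Big(1+\sum_{s=N}^{N'}\phi(\kappa(U,D_s))\Big).$$
\end{lemma}

\begin{proof}
Write $|x|_s=|D_s^{-1}x|$ and $\kappa_s=\kappa(U,D_s)$. Let $E_s$ be the support of $\eta'$ in a maximal pairing at scale $D_s$. It has probability at least $1-\kappa_s$. By maximality, no two of its points satisfy $1\le|x-x'|_s\le M$. As $M\ge2$, the condition $|x-x'|_s<1$ is an equivalence relation on $E_s$.

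Partition the support of $U$ into these classes and, outside $E_s$, the level sets of $\lfloor D_s^{-1}\,\cdot\,\rfloor$. Call this partition $\cQ_s$. Its atoms have $|\cdot|_s$-diameter $O(1)$, and a set of such diameter meets $O(1)$ atoms. So $H(\cQ_s)=H(U;D_s)+O(1)$, and each atom of $\cQ_s$ meets $O(1)$ atoms of $\cQ_{s+1}$. On $E_s\cap E_{s+1}$, the partition $\cQ_s$ determines $\cQ_{s+1}$, because $|x-x'|_s<1$ implies $|x-x'|_{s+1}<M$. Revealing first whether $U\in E_s$ and whether $U\in E_{s+1}$, we get
$$H(\cQ_{s+1}\mid\cQ_s)=O\big(\phi(\kappa_s)+\phi(\kappa_{s+1})\big).$$
Sum over $s$.
\end{proof}

\begin{lemma}\label{count}
Suppose that $H(\eta^{*m})=O(N\log(m+1))$ for all $m\ge1$, and that $\|B_s^{-1}B_{s+1}\|\le\rho$ for $s\ge0$. Put $\kappa_s=\kappa(\eta,B_s)$. Then for $0<\varepsilon<1$,
$$\sum_s\kappa_s=O(N),\qquad\sum_{s:\,\kappa_s\le\varepsilon}\phi(\kappa_s)=O(N\sqrt\varepsilon).$$
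\end{lemma}

\begin{proof}
Let $U$ have law $\eta^{*m}$. Since $B_{s+1}B_{s+1}^T\le B_sB_s^T$, we can realize $O_s=U+B_sG$ by adding independent noise to $O_{s+1}$. So for any auxiliary variable $\Xi$, with $(U,\Xi)$ independent of the noise,
$$I(U;O_{s+1})-I(U;O_s)=I(U;O_{s+1}\mid O_s)\ge I(U;O_{s+1}\mid O_s,\Xi).$$
Sample each of the $m$ summands by choosing a term of a maximal pairing at scale $B_s$, and then tossing a fair coin if the term is a pair. Some pair is chosen with probability at least $\frac12\min\{1,m\kappa_s\}$. Let $\Xi$ reveal everything except the first coin.

Let $\psi(t)$ be the mutual information between a fair choice of $0$ or $t$ and its sum with a standard Gaussian. It is continuous and strictly increasing for $t\ge0$. When there is a coin, the information on the right is at least $\min_{1\le t\le M}(\psi(t/\rho)-\psi(t))>0$. Summing over $s$ gives
$$\sum_s\min\{1,m\kappa_s\}=O(H(U))=O(N\log(m+1)).$$
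The case $m=1$ is the first assertion. The case $m=2^{i+1}$ shows that $\kappa_s\in(2^{-i-1},2^{-i}]$ for $O(N(i+1))$ values of $s$. These contribute $O(N(i+1)^22^{-i})$ to the second sum. Add over the $i$ with $2^{-i-1}<\varepsilon$.
\end{proof}

For $s\ge N$, define
$$k_{N,s}(\theta)=\kappa(Z_{[-s,-s+N)},\Id)=\kappa(Z_{[0,N)},D_s)\circ\sigma^{-s}(\theta),\qquad g_N=\frac1N\sum_{s\ge N}k_{N,s}.$$

\begin{lemma}\label{fewpairs}
If $\Sigma=\{0\}$, then $g_N\to0$ in probability.
\end{lemma}

\begin{proof}
Otherwise $P(g_N>3c)>2c$ for some $c>0$ and infinitely many $N$. Put $b_0=0$. Inductively choose such an $N_i\ge b_{i-1}/c$, and then $b_i$, so that
$$\sum_{s=N_i+b_{i-1}}^{b_i}k_{N_i,s}>cN_i$$
on a set of measure at least $c$. A set of $\theta$ of positive measure lies in infinitely many of these sets. Fix such a $\theta$. For each such $i$, some residue class of $s$ modulo $N_i$ contributes more than $c$, and the corresponding intervals $[-s,-s+N_i)$ are disjoint subsets of $[-b_i,-b_{i-1})$. We obtain disjoint intervals $J$ of negative integers with $\sum_J\kappa(Z_J,\Id)=\infty$.

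Sample the independent vectors $Z_J$ from maximal pairings, as in Lemma \ref{count}. By compactness there is $v$ with $1\le|v|\le M$ such that, for every $\varepsilon>0$, the probabilities of choosing a pair with difference in $B(v,\varepsilon)$ have infinite sum. Fix $m$. By the Borel--Cantelli lemma, for large $n$ at least $m$ such pairs are chosen inside $[-n,0)$, with probability at least $1-\varepsilon$. Condition on everything except the first $m$ of their coins. Then $Z_{[-n,\infty)}$ is within $m\varepsilon$ of a constant plus $v$ times a binomial $(m,\frac12)$ variable. Hence
$$\lim_{n\to\infty}\|f*\eta_n-f*\eta_n*\delta_v\|_1\le2\varepsilon+2\sup_{|x|\le m\varepsilon}\|f-f*\delta_x\|_1+O(m^{-1/2}).$$
Let $\varepsilon\to0$ and then $m\to\infty$. This shows that $v\in\Sigma_\theta$, a contradiction.
\end{proof}

\subsection{Conclusion}
\begin{proof}[Proof of Proposition \ref{structure}]
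Applying Lemma \ref{saturation} at most $q$ times, we find an equivariant $V$ such that $h(Z)=\chi(V)+h(\bar Z)$ and $\bar Z$ has no saturated directions.

If $Z$ is of finite type, we may assume that $\bar Z$ is too. Indeed, by Lemma \ref{split} this holds once $D$ is scalar on each linked class, which is automatic under (F1). Under (F2), let $i,j$ be linked. The central limit theorem for finite Markov chains forces $\log(D_{ii}/D_{jj})=f(y_1)-f(y_0)$ for some function $f$. Multiplying the $i$th coordinate by $e^{f(y_0)}$ replaces $D_{ii}$ by $D_{jj}$. This preserves (F2) and does not affect the assertions of the proposition, so we do it within each linked class before choosing $V$.

We now replace $Z$ by $\bar Z$, so that $\Sigma=\{0\}$. Put $\kappa_s=\kappa(Z_{[0,N)},D_s)$ and $\bar\kappa_s=\int\kappa_s\,dP=\int k_{N,s}\,dP$. By Lemmas \ref{rate} and \ref{upper}, for \eqref{shallow} it suffices to show that
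\begin{equation}\label{goal}
\sum_s\int\phi(\kappa_s)\,dP=o(N)
\end{equation}
when the sum is over $N\le s\le KN$. Letting $N'\to\infty$ in Lemma \ref{upper}, for \eqref{deep} it suffices to show the same for the sum over all $s\ge N$.

Let $\cS_N\subset[N,\infty)$ be any sets of $O(N)$ integers. Then $N^{-1}\sum_{s\in\cS_N}k_{N,s}$ is bounded and at most $g_N$. Lemma \ref{fewpairs} gives $\sum_{s\in\cS_N}\bar\kappa_s=o(N)$. By concavity of $\phi$, \eqref{goal} holds for the sum over $\cS_N$. This proves \eqref{shallow}.

Assume (F1), and let $\eta$ be the $P$-average of the laws of $Z_{[0,N)}$. A sum of $m$ digits takes $(m+1)^{O(1)}$ values, so $\eta^{*m}$ has $(m+1)^{O(N)}$ atoms. Thus Lemma \ref{count} applies with $B_s=D^s$. The set $\cS_N=\{s\ge N:\kappa(\eta,D^s)>\varepsilon\}$ has $O(N/\varepsilon)$ elements, so it contributes $o(N)$ to \eqref{goal}. Since $\bar\kappa_s\le\kappa(\eta,D^s)$, the other $s$ contribute $O(N\sqrt\varepsilon)$. Let $\varepsilon\to0$.

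Assume (F2). Now Lemma \ref{count} applies to the law of $Z_{[0,N)}$ for each fixed $\theta$. The matrices commute, so it applies with $B_s=D_sB$ for any invertible diagonal $B$, uniformly in $B$. Taking $B=\Id$ gives $\int g_N\,dP=O(1)$ and
$$\sum_{s\ge N}\int\phi(\kappa_s)\,dP\le N\log(e/\varepsilon)\int g_N\,dP+O(N\sqrt\varepsilon).$$
By Lemma \ref{fewpairs}, it remains to show that $g_N$ is bounded in $L^2$.

The variables $k_{N,s}$ and $B=D_s(\sigma^{-s}\theta)$ depend only on $y_{-s},\dots,y_{-1}$. Fix these states, and hence $B$. For $r\ge N$ we then have $k_{N,s+r}=\kappa(Z_{[0,N)},D_rB)\circ\sigma^{-s-r}$, which depends only on $(y_n)_{n<-s}$. By the Markov property, the conditional law of $(y_n)_{n<-s}$ is at most a constant times its unconditional law. Hence
$$\E\Big(\sum_{r\ge N}k_{N,s+r}\Bigm|y_{-s},\dots,y_{-1}\Big)\le O(1)\sup_B\int\sum_r\kappa(Z_{[0,N)},D_rB)\,dP=O(N).$$
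The terms with $0\le r<N$ add at most $N$. Expanding the square gives
$$\int g_N^2\,dP\le\frac2{N^2}\sum_{s\ge N}\bar\kappa_s\cdot O(N)=O(1),$$
which completes the proof.
\end{proof}

\end{document}
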